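# Simplicial volume and scalar curvature of open 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the simplicial volume ‖M‖ of every open oriented 3-manifold, with no assumption on its fundamental group, its ends or its reducibility. This proves the conjecture of Bargagnati and Frigerio on the set of values. We also prove that every complete metric on M satisfies ∫(Sc⁻/6)^{3/2} ≥ v₃‖M‖, and that this bound is sharp for every M. A simply connected M has infinite simplicial volume unless it is an increasing union of punctured 3-spheres.

## 1. Introduction

All 3-manifolds are smooth and oriented. *Open* means connected, noncompact and without boundary. We use the following notation.

- ‖M‖ is the locally finite simplicial volume.
- v₃ is the volume of the regular ideal tetrahedron in hyperbolic space.
- Sc is the scalar curvature, and Sc⁻ = max(−Sc, 0).
- MinVol(M) is the infimum of the volumes of complete metrics with |sec| ≤ 1.
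- SV(3) is the set of simplicial volumes of closed 3-manifolds, and SV^lf(3) is the corresponding set for closed and open 3-manifolds.

### Previous results

Bargagnati and Frigerio [BF] proved that an open contractible 3-manifold other than ℝ³ has infinite simplicial volume. Hence it carries no complete finite-volume metric with Ricci curvature bounded below. Following a question of Heuer and Löh, they conjectured that

$$SV^{\rm lf}(3)=SV(3)\cup\{\infty\}.$$

The conjecture was known for tame manifolds [HL], and for irreducible manifolds and manifolds that split along spheres into irreducible ones [BF]. In general no such splitting exists [Sc, Ma].

Perelman's work gives Vol ≥ v₃‖M‖ for closed 3-manifolds with Sc ≥ −6. Agol, Storm and Thurston [AST] extended this to compact manifolds with minimal boundary. Jiang and Vargas Pallete [JV] treated manifolds that admit a finite-volume hyperbolic metric. Gromov's integral inequality for closed n-manifolds, with a dimensional constant, is announced in [OAI]; we do not use it.

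After partial results in [Wa, CLX, YaZ], You and Zhang [YoZ] proved that a complete contractible 3-manifold with Sc ≥ 0 is ℝ³. They also found exhaustions bounded by spheres or tori for one-ended nonparabolic manifolds with Sc ≥ 0 and finite first Betti number.

### New results

A *geometric decomposition* of M is a locally finite family of disjoint spheres and tori that cuts M into compact pieces of the following kind. After its boundary spheres are capped with balls, each piece is Seifert fibred or has a complete finite-volume hyperbolic interior. The surfaces need not be essential.

The *volume* of the decomposition is the sum of the volumes of its hyperbolic pieces. We call M a *graph manifold* if it has a geometric decomposition with no hyperbolic piece.

**Theorem A.** *For every open 3-manifold M, the number v₃‖M‖ is the minimum of the volumes of the geometric decompositions of M, where min ∅ = ∞. In particular SV^lf(3) = SV(3) ∪ {∞}.*

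**Theorem B.** *For every open 3-manifold M,*

$$v_3\|M\|=\inf_g\int_M\Big(\frac{\mathrm{Sc}_g^-}{6}\Big)^{3/2}dV_g=\inf\{\operatorname{Vol}(M,g):\mathrm{Sc}_g\ge-6\},$$

*where both infima are over complete metrics.*

**Theorem C.** *Let M be an open simply connected 3-manifold. If M is an increasing union of punctured 3-spheres, each contained in the interior of the next, then ‖M‖ = 0. Otherwise ‖M‖ = ∞.*

Here a punctured 3-sphere is S³ minus finitely many open balls with disjoint closures.

**Corollary D.** *For an open 3-manifold M, the following are equivalent:*

1. *‖M‖ < ∞;*
2. *M has a geometric decomposition with finitely many hyperbolic pieces;*
3. *MinVol(M) < ∞;*
4. *M has a complete metric with Sc⁻ ∈ L^{3/2}.*

*Moreover, ‖M‖ = 0 if and only if M is a graph manifold, if and only if MinVol(M) = 0.*

A contractible open 3-manifold has one end. In that case the punctured spheres of Theorem C can be enlarged to balls, so M ≅ ℝ³ by [Br]. Thus Theorem C contains the main theorem of [BF].

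With Theorem B, it follows that **every complete metric on a contractible open 3-manifold other than ℝ³ has ∫(Sc⁻)^{3/2} = ∞**. This strengthens both the Ricci curvature corollary of [BF] and the contractible theorem of [YoZ].

Theorems A and B also show that every complete open 3-manifold with Sc ≥ 0 is a graph manifold. Completeness is needed, since the Whitehead manifold is an open subset of S³.

## 2. Conventions and quoted results

A *domain* is a compact codimension-0 submanifold, possibly empty or disconnected. A compact 3-manifold P is *admissible* if its boundary consists of spheres and tori. We write ‖P‖ for its relative simplicial volume, and P̂ for P with its boundary spheres capped. Bounded cohomology has real coefficients.

**(F1) Geometrization and simplicial volume** [AFW, Gr1, So]. For admissible P we have ‖P‖ = ‖P̂‖, and this number is additive under cutting along spheres. It is 0 for Seifert manifolds and Vol/v₃ for hyperbolic ones. Every admissible P has a finite geometric decomposition of volume v₃‖P‖.

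The set v₃·SV(3) consists of the finite sums of volumes of finite-volume hyperbolic 3-manifolds. These volumes are bounded away from zero. So there is c₀ > 0 such that ‖P‖ is either 0 or at least c₀.

**(F2) Amenable subspaces** [BBFIPP, Theorem 2]. Let (X,Y) be a countable CW pair in which every component of Y has amenable fundamental group. Then H³_b(X,Y) → H³_b(X) is an isometric isomorphism. Also, H³_b vanishes for a connected manifold with amenable fundamental group. By duality [Fr, Lemma 6.1], ‖P‖ is the maximum value on [P,∂P] of a class of norm at most 1 in H³_b(P,∂P).

**(F3) Special cocycles** [BBFIPP; Fr, Corollary 5.18]. Let P be connected and admissible. Let P̃* be the set obtained from its universal cover by collapsing each boundary component to a point. Given β ∈ H³_b(P,∂P) and ε > 0, there is a π₁(P)-invariant alternating cocycle f: (P̃*)⁴ → ℝ with ‖f‖_∞ ≤ ‖β‖ + ε that represents β when evaluated on the vertices of lifted simplices.

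**(F4)** [BF, Proposition 3.2]. If M is open and ‖M‖ < ∞, then every compact subset of M lies in an admissible domain.

**(F5)** [AST, Theorem 7.1 of the arXiv version]. If X is a compact Riemannian 3-manifold with Sc ≥ −6 and minimal boundary, then Vol(X) ≥ ½v₃‖DX‖. Here DX is the double of X.

We also need the gluing estimate used in [BF, §7].

**Lemma 1.** *If a locally finite family of disjoint spheres and tori cuts M into compact pieces P₁, P₂, …, then ‖M‖ ≤ Σ‖Pᵢ‖.*

*Proof.* By [MM], there is θ such that every null-homologous 2-cycle c in S² or T² bounds a chain of norm at most θ‖c‖₁. By Gromov's equivalence theorem [Gr1, BBFIPP], Pᵢ has a relative fundamental cycle zᵢ with

$$\|z_i\|_1+\theta\|\partial z_i\|_1\le\|P_i\|+2^{-i}\varepsilon .$$

On each cutting surface, the two boundary contributions sum to a null-homologous cycle. Subtract the fillings of these cycles from Σzᵢ. The result is a locally finite fundamental cycle of norm at most Σ‖Pᵢ‖ + ε. ∎

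## 3. The volume of a domain inside an ambient manifold

In this section X is a 3-manifold with finitely many components and compact, possibly empty, boundary.

Let P ⊂ X be an admissible domain and β ∈ H³_b(X). By (F2), the restriction β|_P comes from a unique class in H³_b(P,∂P). Let ⟨β,P⟩ be the value of that class on [P,∂P], and set

$$\|P\|_X=\sup\{\langle\beta,P\rangle:\ \beta\in H^3_b(X),\ \|\beta\|\le1\}.$$

We say that P is *null in X* if ‖P‖_X = 0. We have ‖P‖_P = ‖P‖, and ‖P‖_Y ≤ ‖P‖_X whenever X ⊂ Y.

The number ⟨β,P⟩ is unchanged by an isotopy of the embedding of P. It is also additive when domains P₁ and P₂ with disjoint interiors meet along whole boundary components. To see this, use (F2) to represent β by a cocycle vanishing on ∂P₁ ∪ ∂P₂.

Call an admissible domain P ⊂ int X *injective* if each component of ∂P is π₁-injective in X. Set

$$s(X)=\sup\{\|P\|: P\text{ is an injective domain in }X\}.$$

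The next lemma is a version of [BF, Proposition 2.3] for disconnected domains. Its proof is the tree argument of [BBFIPP].

**Lemma 2.** *Let P be injective in X and let ε > 0. There is a 3-cocycle on X of norm at most 1 + ε that vanishes on X ∖ int P and takes the value ‖P‖ on [P,∂P]. In particular ‖P‖_X = ‖P‖.*

*Proof.* We may assume that X is connected. By van Kampen's theorem, each component Q of the preimage of P in X̃ is the universal cover of a component of P. By (F2) and (F3), we can choose an equivariant family of alternating cocycles f_Q on the sets Q*, of norm at most 1 + ε, that realize the simplicial volumes of the components of P.

Every component of ∂Q separates X̃. Define p_Q: X̃ → Q* to be the identity on int Q, and to send each boundary component, together with everything behind it, to the corresponding point. Put

$$f(x_0,\dots,x_3)=\sum_Q f_Q(p_Qx_0,\dots,p_Qx_3).$$

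If Q ≠ Q′, every point x satisfies p_Q(x) = p_Q(Q′) or p_{Q′}(x) = p_{Q′}(Q). Two of the four points satisfy the same alternative. By alternation, one of the terms indexed by Q and Q′ therefore vanishes.

So the sum has at most one nonzero term, and f is an invariant cocycle of norm at most 1 + ε. Evaluate it on the vertices of lifted simplices. The term indexed by Q vanishes on every simplex that misses int Q, and this gives the remaining properties. ∎

**Lemma 3.**

(a) *If X is compact, then 2s(X) ≤ ‖DX‖.*

(b) *If M is open, then s(M) ≤ ‖M‖.*

(c) *If M is open and ‖M‖ < ∞, then s(M ∖ int K) < ∞ for every domain K.*

*Proof.* Let z be a locally finite relative fundamental cycle of (X,∂X). The finitely many simplices of z that meet an injective domain P represent [P,∂P] in H₃(X, X ∖ int P). Lemma 2 therefore gives s(X) ≤ ‖z‖₁. This proves (b).

For (a), the double DX retracts onto each of its halves. So the union of an injective domain of X and its mirror image is injective in DX, and 2s(X) ≤ s(DX) ≤ ‖DX‖.

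For (c), put X = M ∖ int K. Write a fundamental cycle of M of finite norm as z₀ + z₁, where z₀ consists of the finitely many simplices that meet K. By excision,

$$z_0=k+y+\partial w,$$

where k is a relative fundamental cycle of K, y is a finite chain in X, and w is a finite chain in M. Then z₁ + y is a locally finite relative fundamental cycle of X of finite norm. ∎

### Compressions

Let P₁, …, P_k ⊂ int X be admissible domains with disjoint interiors that meet only along whole boundary components. Let F be the union of their boundaries. The *regions* are the Pᵢ and the closure of the complement of their union.

Suppose that D ⊂ int X is an embedded disc such that D ∩ F = ∂D is an essential curve on a torus T ⊂ F. A *compression* transfers a thin neighbourhood of D from the region containing D to the region on the other side of T.

Each Pᵢ is then unchanged, gains a 2-handle, or is cut along a disc. The torus T becomes a sphere, so only finitely many successive compressions are possible. When none is possible, the loop theorem and van Kampen's theorem show that every component of F is π₁-injective in X.

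**Lemma 4.**

(a) *Suppose that a compression changes P to P′. Then ⟨β,P⟩ = ⟨β,P′⟩ for every bounded class β on any manifold containing both.*

(b) *Suppose that X′ is obtained by cutting X along a properly embedded disc. If P ⊂ X′ is null in X, then it is null in X′.*

(c) *In (a), if ‖P‖ = 0 then ‖P′‖ = 0.*

*Proof.* (a) Up to isotopy, the larger of the two domains is the union of the smaller one and a once-punctured solid torus V, glued along a boundary component. Here V is a collar of T together with the neighbourhood of D. Since H³_b(V) = 0, additivity gives the claim.

(b) The manifold X is X′ with a 1-handle attached. So for each component C of X′ there is a map r_C: X → C that is the identity on C and constant on the other components of X′. For β ∈ H³_b(X′), the class Σ_C r_C*(β|_C) restricts to β. Thus H³_b(X) → H³_b(X′) is onto.

(c) If P ⊂ P′, then P is null in P′. By (a), P′ is null in P′. If P′ ⊂ P, then P′ is null in P by (a), and hence in P′ by (b). ∎

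**Lemma 5.** *For P₁, …, P_k as above, Σ‖Pᵢ‖_X ≤ s(X). For every admissible domain P ⊂ int X, the number ‖P‖_X is 0 or at least c₀. Moreover, ‖P‖_{X′} = ‖P‖_X for every sufficiently large domain X′ ⊂ X.*

*Proof.* Compress as long as possible, obtaining injective domains Pᵢ′. Lemmas 4(a) and 2 give ‖Pᵢ‖_X = ‖Pᵢ′‖. After a slight shrinking the Pᵢ′ are disjoint, and their union is injective. This proves the first assertion, and (F1) gives the second.

If the interior of X′ contains P and the neighbourhoods of all the discs used, then

$$\|P\|_X\le\|P\|_{X'}=\|P'\|_{X'}\le\|P'\|=\|P\|_X .\qquad∎$$

## 4. The structure theorem

An *admissible exhaustion* of M is a sequence of admissible domains K₀, K₁, … with Kₙ ⊂ int Kₙ₊₁ and union M. Its *layers* are L₀ = K₀ and Lₙ = Kₙ ∖ int Kₙ₋₁.

One cannot simply compress all the surfaces ∂Kₙ, because infinitely many discs may pass through one compact set. We show that three locally finite rounds of compressions suffice.

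**Proposition 6.** *Let M be an open 3-manifold such that:*

(i) *every compact subset lies in an admissible domain;*

(ii) *s(M ∖ int K) < ∞ for every domain K.*

*Then M has an admissible exhaustion with ‖Lₙ‖ = 0 for all n ≥ 1 and ‖L₀‖ = s(M) = ‖M‖.*

*Proof.* For an admissible exhaustion and n ≥ 2, put

$$N_n=L_{n-1}\cup L_n\cup L_{n+1}=K_{n+1}\setminus\operatorname{int}K_{n-2}.$$

**Step 1: there is an admissible exhaustion in which Lₙ is null in Nₙ for all n ≥ 2.**

By (i), there is an admissible exhaustion (A_j). Let B_j be its layers, and put X_a = M ∖ int A_a. By Lemma 5 and (ii),

$$\sum_{j\ge a+2}\|B_j\|_{X_a}\le s(X_a)<\infty .$$

Every nonzero term is at least c₀. So there is p(a) ≥ a + 1 such that B_j is null in X_a for all j > p(a). By Lemma 5, each such B_j is null in A_c ∖ int A_a once c is large enough, depending on j.

Choose a₀ < a₁ < … inductively with aₙ₊₁ ≥ p(aₙ). For n ≥ 2, also take aₙ₊₁ so large that the finitely many B_j with aₙ₋₁ < j ≤ aₙ are null in $A_{a_{n+1}}\setminus\operatorname{int}A_{a_{n-2}}$. This is possible because aₙ₋₁ ≥ p(aₙ₋₂). By additivity, $K_n=A_{a_n}$ has the required property.

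**Step 2: a compression of ⋃∂K_m preserves each of the properties "Lₙ is null in Nₙ" and "‖Lₙ‖ = 0".**

A compression changes a single K_m and gives another admissible exhaustion. The second property is preserved by Lemma 4(c). For the first there are three cases.

- If m ∈ {n − 1, n}, then Nₙ is unchanged and Lemma 4(a) applies.
- If m ∈ {n − 2, n + 1}, then Lₙ is unchanged, and Nₙ is either enlarged or cut along a disc. Enlarging preserves nullity, and cutting does so by Lemma 4(b).
- For other m, neither Lₙ nor Nₙ changes.

**Step 3: we can arrange that ‖Lₙ‖ = 0 for all n ≥ 1.**

Perform three rounds, indexed by r = 0, 1, 2. In round r, for each n ≥ 2 with n ≡ r mod 3, compress ∂Lₙ inside the current Nₙ as long as possible.

The domains Nₙ used in one round have disjoint interiors. Their boundaries stay fixed during that round, and each contains only finitely many compressions. So the round produces an admissible exhaustion.

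Each L_k and each N_k is affected by only finitely many of these compressions, so Step 2 applies. After round r, every Lₙ with n ≥ 2 and n ≡ r is both injective and null in Nₙ. By Lemma 2, ‖Lₙ‖ = 0. Later rounds preserve this equality.

After the three rounds, ‖Lₙ‖ = 0 for all n ≥ 2. Discard K₀ and renumber.

**Step 4: the first layer.**

By Lemma 5, choose b ≥ 1 with $\|L_0\|_{K_b}=\|L_0\|_M$. Compress ∂K₀ ∪ … ∪ ∂K_{b−1} inside K_b as long as possible. The layers of positive index still have simplicial volume zero. By Lemmas 2, 4(a) and 5, the new first layer L₀′ satisfies

$$\|L_0'\|=\|L_0'\|_{K_b}=\|L_0\|_{K_b}=\|L_0\|_M\le s(M).$$

Lemmas 3(b) and 1 give s(M) ≤ ‖M‖ ≤ ‖L₀′‖. So equality holds throughout. ∎

**Proof of Theorem A.** By Lemma 1 and (F1), every geometric decomposition has volume at least v₃‖M‖. This settles the case ‖M‖ = ∞.

If ‖M‖ < ∞, then (F4) and Lemma 3(c) verify the hypotheses of Proposition 6. Decomposing each layer by (F1) gives a geometric decomposition of volume v₃‖M‖. Also ‖M‖ = ‖L₀‖ ∈ SV(3).

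The inclusion SV(3) ⊂ SV^lf(3) holds by definition, and the value ∞ occurs by [BF]. ∎

## 5. The scalar curvature inequality

Let (M,g) be complete and open, with ‖Sc⁻‖_{3/2} < ∞. We will verify the hypotheses of Proposition 6 and bound s(M).

The mean curvature H of a boundary is the divergence of its outward unit normal ν. The first lemma gives large domains on which the negative part of H can be absorbed at arbitrarily small cost.

**Lemma 7.** *Let C ⊂ M be compact and let ε > 0. There are a domain Ω with C ⊂ int Ω and a bounded function W ≥ 0 with ‖W‖_{3/2} ≤ ε such that, for every smooth u on Ω,*

$$-2\int_{\partial\Omega}Hu^2\le\int_\Omega\big(4|\nabla u|^2+Wu^2\big).$$

*Proof.* By completeness there is a smooth proper function ρ, bounded below, with |∇ρ| ≤ 1. After adding a constant, we may assume that C ⊂ {ρ < −2} and that −2 is a regular value.

Choose a smooth function ψ with ψ = 0 on (−∞,0], ψ = 1 on [1,∞) and 0 ≤ ψ′ ≤ 2. For a regular value τ ≥ 2, put

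$$b=\frac{2\psi(\rho)}{\tau-\rho}\quad\text{on }\{\rho<\tau\},\qquad W=\frac{12}{\tau-1}\,\mathbf 1_{\{0\le\rho\le1\}}.$$

Then

$$2|\nabla b|-b^2\le W.\tag{1}$$

The set {0 ≤ ρ ≤ 1} is compact and independent of τ. So we can fix τ with ‖W‖_{3/2} ≤ ε.

Choose a smooth function h on {−2 < ρ < τ} that equals −b where ρ ≥ 0, is nonnegative where ρ ≤ 0, and tends to +∞ as ρ → −2. It tends to −∞ as ρ → τ.

Let B be a component of {−2 ≤ ρ ≤ τ} that meets both boundary levels. We use the existence theorem for Gromov's μ-bubbles [Gr2; Zh, Proposition 2.1; CL]. Among sets E ⊂ B that contain a neighbourhood of the lower level and miss a neighbourhood of the upper level, the functional

$$\operatorname{Area}(\partial E\cap\operatorname{int}B)-\int_B(\mathbf 1_E-\mathbf 1_{E_0})\,h$$

has a minimizer E_B. Here E₀ is a fixed reference set of the same kind. The frontier Σ_B of E_B is a smooth closed surface in int B, and H = h ≥ −b on it.

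Let Ω be the union of {ρ ≤ −2}, the closed sets E_B, and the components of {−2 ≤ ρ ≤ τ} that miss the upper level. Then ∂Ω = ⋃Σ_B.

Put φ = bu². For almost every t > 0, comparing E_B with E_B ∖ {φ > t} gives

$$\operatorname{Area}(\Sigma_B\cap\{\varphi>t\})+\int_{E_B\cap\{\varphi>t\}}b\ \le\ \operatorname{Area}(E_B\cap\{\varphi=t\}).$$

Integrate in t and use the coarea formula. This gives

$$\begin{aligned}2\int_{\Sigma_B}bu^2&\le\int_{E_B}\big(2|\nabla b|u^2+4b|u||\nabla u|-2b^2u^2\big)\\&\le\int_{E_B}\big(4|\nabla u|^2+(2|\nabla b|-b^2)u^2\big).\end{aligned}$$

Now use (1) and sum over B. ∎

For a domain X ⊂ M, put

$$\mathcal Q(u)=\int_X\big(8|\nabla u|^2+\mathrm{Sc}\,u^2\big)+2\int_{\partial X}Hu^2 .$$

**Lemma 8.** *For every ε > 0 there is a smooth u > 0 on X such that u⁴g has Sc ≥ −6 and minimal boundary, and 𝒬(u) + 6∫u⁶ ≤ ε.*

*Proof.* We may assume that X is connected. Put 𝓛 = −8Δ + Sc. The metric u⁴g has scalar curvature u⁻⁵𝓛u. Its boundary is minimal exactly when 4∂_νu + Hu = 0, and in that case 𝒬(u) = ∫u𝓛u.

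Let φ > 0 be the first eigenfunction of 𝓛 with this boundary condition, and let λ be its eigenvalue. If λ ≥ 0, take u to be a small multiple of φ.

If λ < 0, then g′ = φ⁴g has negative scalar curvature and minimal boundary. Consider the Neumann problem

$$-8\Delta_{g'}w+\mathrm{Sc}_{g'}w+6w^5=0 .$$

Small positive constants are subsolutions and large constants are supersolutions, so there is a smooth positive solution w. Then u = wφ satisfies 𝓛u = −6u⁵ and the boundary condition. Hence 𝒬(u) + 6∫u⁶ = 0. ∎

### A uniform estimate

Fix a domain K, possibly empty, and a compact collar U of ∂K in M ∖ int K. The trace inequality on U and Hölder's inequality give a constant A_K, with A_∅ = 0, such that

$$2\int_{\partial K}|H|u^2\le2\int_U|\nabla u|^2+A_K\|u\|_{L^6(U)}^2 .$$

Given a compact set C ⊃ K ∪ U and 0 < ε ≤ 1, take Ω from Lemma 7. Put X = Ω ∖ int K, take u from Lemma 8, and write

$$\tilde g=u^4g,\qquad V=\int_Xu^6=\operatorname{Vol}(X,\tilde g),\qquad \mathcal E=\int_X|\nabla u|^2 .$$

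The two boundary estimates and Hölder's inequality give

$$\mathcal Q(u)\ge 2\mathcal E-\big(\|\mathrm{Sc}^-\|_{3/2}+A_K+\varepsilon\big)V^{1/3}.$$

Therefore

$$2\mathcal E+6V\le\big(\|\mathrm{Sc}^-\|_{3/2}+A_K+\varepsilon\big)V^{1/3}+\varepsilon.\tag{2}$$

In particular, **𝓔 and V are bounded by a constant Λ_K that is independent of C and ε.**

### Hypothesis (ii) and the bound on s(M)

Let P be injective in M ∖ int K, and choose C to contain P. Then P is injective in X. By Lemma 3(a) and (F5),

$$v_3\|P\|\le\tfrac12v_3\|DX\|\le V\le\Lambda_K .$$

This proves (ii). For K = ∅, let ε → 0 in (2) and then take the supremum over P. This gives

$$v_3\,s(M)\le\int_M(\mathrm{Sc}^-/6)^{3/2}.\tag{3}$$

### Hypothesis (i)

Let K be nonempty, and let r = dist_g(·,K). We first separate ∂K from ∂Ω by a surface of small g̃-area.

Let 0 < δ < 1 and R ≥ 1. Choose C to contain {r ≤ R}, which is compact by completeness. Let χ(t) equal 1 for t ≤ δ², equal 0 for t ≥ δ, and be affine in log t in between. On X define

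$$f=\max\big\{\min(r/R,1),\ \min(r,1)\,\chi(u)\big\}.$$

This Lipschitz function is 0 on ∂K and 1 on ∂Ω. It equals min(r,1) wherever u ≤ δ². Hence, almost everywhere,

$$|\nabla f|\le\frac1R\mathbf 1_{\{u>\delta^2\}}+\mathbf 1_{\{r\le1,\ u\le\delta\}}+\frac{|\nabla u|}{u\log(1/\delta)} .$$

It follows that

$$\int_X|\nabla f|_{\tilde g}\,dV_{\tilde g}=\int_X|\nabla f|\,u^4\le\frac{V}{R\delta^4}+\delta^4\operatorname{Vol}_g\{r\le1\}+\frac{\sqrt{\mathcal EV}}{\log(1/\delta)} .$$

Since 𝓔 and V are at most Λ_K, we can choose first δ and then R so that the right side is less than 1. By the coarea formula, some set {f < t} with 0 < t < 1 has g̃-perimeter less than 1 in int X. This set contains a neighbourhood of ∂K and misses a neighbourhood of ∂Ω.

Multiply g̃ by (1 + ηζ)⁴, where ζ is smooth with ∂_νζ > 0 and η > 0 is small. The boundary of X becomes strictly mean convex, Sc ≥ −7, and the perimeter stays below 1.

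Now minimize perimeter among sets that contain a neighbourhood of ∂K and miss a neighbourhood of ∂Ω. Strict mean convexity makes ∂X a barrier. Standard existence and regularity theory therefore gives a minimizer E whose frontier is a smooth, two-sided, stable minimal surface in int X, of area less than 1.

Let Σ be a component of this surface, with second fundamental form A. As in [SY], stability with the test function 1 and the Gauss equation give

$$2\pi\chi(\Sigma)\ge\tfrac12\int_\Sigma(\mathrm{Sc}+|A|^2)>-\tfrac72>-4\pi ,$$

where χ(Σ) is the Euler characteristic. So Σ is a sphere or a torus. Thus K ∪ Ē is an admissible domain containing K, which proves (i).

### Conclusion

Proposition 6 now gives ‖M‖ = s(M). By (3),

$$v_3\|M\|\le\int_M(\mathrm{Sc}_g^-/6)^{3/2}\,dV_g\qquad\text{for every complete }g.\tag{4}$$

We assumed that the integral is finite; otherwise (4) is trivial.

## 6. Construction of metrics

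If Sc ≥ −6, the right side of (4) is at most Vol(M,g). So to finish Theorem B we need complete metrics with Sc ≥ −6 and volume close to v₃‖M‖, whenever this number is finite. The construction uses the collapsing method of Cheeger and Gromov [CG].

**Lemma 9.** *Let q₀ and q₁ be translation-invariant metrics on T², of areas a₀ and a₁. For some ℓ ≥ 1, there is a metric dt² + q(t) on T² × [0,ℓ] that equals dt² + q₀ and dt² + q₁ near the two ends, has |sec| ≤ 1, and has volume at most 5e²(a₀ + a₁).*

*Proof.* Join q₀/a₀ to q₁/a₁ by a smooth path q̄, parametrized by [0,1], of translation-invariant metrics of area 1. Take it constant near its ends. For large ℓ, choose a smooth function φ within distance 1 of

$$\max\{\tfrac12\log a_0-t/10,\ \tfrac12\log a_1-(\ell-t)/10\}.$$

We can require that φ equals ½ log a₀ and ½ log a₁ near the two ends, and that |φ′|, |φ″| ≤ 1/5.

Put q(t) = e^{2φ(t)} q̄(t/ℓ). The volume is ∫e^{2φ} ≤ 5e²(a₀ + a₁). The slices are flat, with parallel shape operator φ′·Id + O(1/ℓ), whose t-derivative is φ″·Id + O(1/ℓ²). So |sec| ≤ 1 for large ℓ. ∎

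**End of the proof of Theorem B.** Assume that ‖M‖ < ∞. By Theorem A there is a geometric decomposition of volume v₃‖M‖. It has finitely many hyperbolic pieces. Cut M along the spheres of the decomposition and cap them with balls.

Add finitely many tori in each Seifert piece, disjoint from the caps, so that:

- every non-hyperbolic piece is a product Σ × S¹ with Σ a compact orientable surface;
- every cap in a non-hyperbolic piece is the only cap in a piece D² × S¹.

To do this, split off fibred solid tori and the parts lying over Möbius bands. The latter also fibre over a disc with two cone points, and can be split further. The resulting family 𝒯 of tori is locally finite in M.

Fix ε > 0. Give each piece Σ × S¹ a metric g_Σ + δ²dθ², where g_Σ has curvature in [−1,1] and is a product near ∂Σ. Choose δ separately for each piece, so small that the volumes and boundary areas of all these pieces sum to less than ε.

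Give each hyperbolic piece its hyperbolic metric. In a cusp dt² + e^{−2t}q, replace −t for t ≥ t₀ by a smooth continuation φ with

$$-1\le\varphi'\le0,\qquad0\le\varphi''\le\varepsilon,\qquad\varphi'=0\ \text{ for }t\ge t_0+2/\varepsilon .$$

Truncate the cusp at t₀ + 2/ε + 1. Then Sc = −4φ″ − 6φ′² ≥ −6 − 4ε. For large t₀, the volumes of the modified parts and their boundary areas sum to less than ε.

Isotope the gluing maps to linear maps, and insert a neck from Lemma 9 at each torus of 𝒯.

Finally, restore the spheres by Gromov–Lawson tunnels [GL]. Such a tunnel can be attached inside arbitrarily small balls, with an arbitrarily small loss in the lower bound on Sc and an arbitrarily small gain in volume [Sw]. We use disjoint balls and summable volume errors. The result is a metric on M with

$$\mathrm{Sc}\ge-6-5\varepsilon,\qquad\operatorname{Vol}\le v_3\|M\|+O(\varepsilon).$$

The pieces of M cut along 𝒯 are compact, because there are only finitely many hyperbolic pieces. So every divergent path crosses infinitely many necks, each of length at least 1. Hence the metric is complete. Rescale to obtain Sc ≥ −6, and let ε → 0. ∎

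**Proof of Corollary D.** Theorem A gives (1) ⇔ (2). It also shows that ‖M‖ = 0 exactly when M is a graph manifold. The implication (3) ⇒ (4) is immediate, and (4) ⇒ (1) follows from Theorem B. Theorem B also gives MinVol(M) ≥ v₃‖M‖.

It remains to bound MinVol(M) from above when (2) holds. Cut M itself along the family 𝒯 constructed above. All but finitely many pieces are of the form Σ × S¹ or (D² × S¹) # (D² × S¹). There are no exceptions if the decomposition has no hyperbolic piece.

The manifold (D² × S¹) # (D² × S¹) is obtained from (pair of pants) × S¹ by filling one boundary torus along the fibre. So one more torus splits it into two products.

Give the product pieces the small metrics used above. Give each exceptional piece any metric that is a flat product near its boundary, scaled so that |sec| ≤ 1. Inserting necks gives a complete metric with |sec| ≤ 1 and finite volume. If there are no exceptional pieces, the volume is O(ε). ∎

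## 7. Simply connected manifolds

In this section M is open and simply connected, so every closed connected surface in M separates.

Consider domains G ⊂ Y ⊂ M such that each component of ∂G either is a component of ∂Y or lies in int Y. Call these components *outer* and *inner* respectively. The *image* of a torus means the image of its fundamental group in the fundamental group of the component of Y containing it.

**Lemma 10.** *Let G be connected and admissible, and suppose that Ĝ is a union, along tori, of Seifert manifolds with incompressible boundary. If G has both an outer torus and an inner torus, then some inner torus has infinite image.*

*Proof.* Fix Y. Take a counterexample G with the fewest Seifert pieces and, subject to that, the fewest inner tori. Choose the tori between the pieces to be disjoint from the caps.

An outer torus has infinite image, because the kernel of H₁(∂Y;ℚ) → H₁(Y;ℚ) is isotropic for the intersection form. A torus between two Seifert pieces also has infinite image. Otherwise we could cut along it and keep a side containing an outer torus, obtaining a smaller counterexample.

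The inner tori are not π₁-injective in Y. So the inner boundary has a compressing disc D ⊂ int Y, with ∂D on an inner torus T. Since ∂Ĝ is incompressible, the interior of D lies outside G.

Let S be the Seifert piece containing T. It has a boundary torus T′ that is outer or lies between two pieces. So T′ has infinite image. A fibre of S can be taken on T, so it has finite order in π₁(Y).

*Case 1: ∂D is not isotopic in T to a fibre.* The Dehn filling S′ of S along ∂D is Seifert fibred, and a punctured copy of it lies in Y.

If S′ were a solid torus, its fibre would generate a subgroup of finite index in π₁(S′). Then T′ would have finite image. So S′ has incompressible boundary.

Let G′ be the union of G and a thin neighbourhood of D. It has the same number of Seifert pieces as G and one fewer inner torus. By minimality, it has no inner torus. Its inner boundary therefore consists of spheres, so π₁(G′) injects into π₁(Y). But the fibre has infinite order in π₁(G′), a contradiction.

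*Case 2: ∂D is isotopic in T to a fibre.* Let c and c′ be the boundary circles of the base of S that lie under T and T′. Choose a proper arc α, with endpoints on c, that cuts off an annulus with no cone points. We take this annulus to be bounded by c′ and α ∪ c₁, where c₁ is a subarc of c. After an isotopy, no cap meets the part of S over this annulus.

Cap the vertical annulus over α with two parallel copies of D. The resulting sphere separates the component of Y that contains it. Let Y′ be the side containing T′. Then π₁(Y′) is a free factor of π₁(Y), and the fibre is trivial in π₁(Y′).

A loop in T that projects homeomorphically to c meets Y′ in the arc over c₁. The projection π₁(Y) → π₁(Y′) therefore sends this loop, up to conjugacy and orientation, to a loop in T′ over c′. The first loop has finite order, so the second does too.

The second loop and the fibre generate π₁(T′). Hence T′ has finite image, a contradiction. ∎

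**Proof of Theorem C.** By van Kampen's theorem, a connected domain in M bounded by spheres is simply connected. By the Poincaré conjecture, it is a punctured 3-sphere. So if M is exhausted by punctured spheres, the components of all layers are punctured spheres, and Lemma 1 gives ‖M‖ = 0.

Conversely, suppose that ‖M‖ < ∞. Since H³_b(M) = 0, Lemma 2 gives s(M) = 0. By (F4), Lemma 3(c) and Proposition 6, there is an admissible exhaustion whose layers all have simplicial volume zero.

Fix K = K_a. Choose Y = K_b, with b > a so large that every loop in K is null-homotopic in Y. The domain Z = Y ∖ int K is a union of layers, each null in Z. So ‖Z‖ = 0.

Cut Z along finitely many spheres into connected pieces G with Ĝ irreducible. By (F1), each has ‖G‖ = 0.

Suppose that some G has one boundary torus on ∂K and another on ∂Y. Then Ĝ is not a solid torus, so its boundary is incompressible. Since ‖G‖ = 0, its torus decomposition consists of Seifert manifolds with incompressible boundary. All its inner tori lie on ∂K and so have trivial image. This contradicts Lemma 10.

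Therefore the union of K with the pieces that have no torus on ∂Y is a domain bounded by spheres. Since a was arbitrary, every compact connected subset of M lies in a punctured 3-sphere. This gives the required exhaustion. ∎
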